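\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newcommand\al{\alpha}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\sig{\sigma}
\newcommand\bC{{\mathbb C}}
\newcommand\bH{{\mathbb H}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\frk{{\mathfrak k}}
\newcommand\fl{{\mathfrak l}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fr{{\mathfrak r}}
\newcommand\ft{{\mathfrak t}}
\newcommand\fu{{\mathfrak u}}
\newcommand\CB{{\mathcal B}}
\newcommand\CF{{\mathcal F}}
\newcommand\CH{{\mathcal H}}
\newcommand\CM{{\mathcal M}}
\newcommand\sC{{\mathsf C}}
\newcommand\sD{{\mathsf D}}
\newcommand\ovl{\overline}
\newcommand\wti{\widetilde}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\sgn}{sgn}

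\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Dirac cohomology of irreducible modules]{Dirac cohomology of irreducible Harish-Chandra modules: A multiplicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Dirac cohomology of every irreducible Harish-Chandra module, unitary or not, of a connected real reductive group. Up to a fixed power of two, each multiplicity is the dimension of a weight space in nilpotent Lie algebra homology. It is also the absolute value of an explicit alternating sum of $K$-type multiplicities. For complex groups this number is the value at $1$ of a Kazhdan--Lusztig polynomial. Thus the multiplicity-one theorem of Barbasch, Dong and Wong for unitary modules extends to exactly those modules with nonzero Dirac cohomology whose Schubert variety is rationally smooth.
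\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Parthasarathy \cite{P} used the Dirac operator to construct discrete series representations. Vogan \cite{V3} later turned it into an invariant of arbitrary Harish-Chandra modules, the {\bf Dirac cohomology}. For infinite-dimensional modules, most computations of this invariant rely on unitarity, which makes the operator self-adjoint. In this paper we compute it for all irreducible modules.

Let $G$ be a connected real reductive Lie group whose derived group has finite center. It need not be linear. Let $\theta$ be a Cartan involution with maximal compact subgroup $K$ and complexified Cartan decomposition $\fg=\frk\oplus\fp$. Let $\langle\ ,\ \rangle$ be a nondegenerate invariant form, preserved by $\theta$, which is negative definite on $\frk_0$ and positive definite on $\fp_0$. For an orthonormal basis $\{Z_i\}$ of $\fp_0$, put
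$$D=\sum_i Z_i\otimes Z_i\in U(\fg)\otimes C(\fp).$$
If $\pi$ is a $(\fg,K)$-module and $S_G$ is a spin module for the Clifford algebra $C(\fp)$, then $D$ acts on $\pi\otimes S_G$, and
$$H_D(\pi)=\Ker D/(\Ker D\cap\operatorname{Im}D)$$
is a genuine module for the spin double cover $\wti K$ of $K$.

Let $T\subset K$ be a maximal torus and $\fh=\ft\oplus\fa$ the centralizer of $\ft$ in $\fg$. Put $a=\dim\fa$ and regard $\ft^*$ as a subspace of $\fh^*$. The Weyl groups of $(\fg,\fh)$ and $(\frk,\ft)$ are $W$ and $W_K$. Fix positive roots for $(\frk,\ft)$, with half sum $\rho_c$, and write $V(\eta)$ for the irreducible $\frk$-module of highest weight $\eta$. The following theorem of Huang and Pand\v zi\'c leaves finitely many $\wti K$-types to consider.

\begin{theorem}[\cite{HP1}]\label{thm:HP}
If $\pi$ is irreducible and $V(\tau)$ occurs in $H_D(\pi)$, then $\pi$ has infinitesimal character $\tau+\rho_c$.
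\end{theorem}

\subsection{Complex groups}
Suppose that $G$ is complex, of rank $l$, so that $a=l$. We use Zhelobenko parameters as in \cite{BDW}. The principal series $X(\la_L,\la_R)$ is induced from the character which is $\la_L-\la_R$ on $\ft$ and $\la_L+\la_R$ on $\fa$, and $J(\la_L,\la_R)$ is its lowest $K$-type subquotient. By Theorem \ref{thm:HP}, an irreducible module with nonzero Dirac cohomology has the form
\begin{equation}\label{eq:cand}
\pi=J(\la,-w\la),\qquad w\in W_K,
\end{equation}
where $2\la$ and $\la+w\la$ are characters of $T$ and $\la$ is dominant regular. Moreover, $H_D(\pi)$ is a multiple of $V(2\la-\rho_c)$.

Barbasch, Dong and Wong \cite{BDW} proved the following for the classical groups, confirming a conjecture in \cite{BP}: if $\pi$ is \emph{unitary} and $H_D(\pi)\neq0$, then
\begin{equation}\label{eq:multone}
H_D(\pi)=2^{[l/2]}\,V(2\la-\rho_c).
\end{equation}
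The exceptional groups were treated in \cite{DD,D,DW}, and the last case $E_8$ by Barbasch and Wong \cite{BW}. These proofs classify the relevant unitary modules type by type.

Our first result removes the unitarity hypothesis. Let $W_\la$ be the group of $w\in W_K$ such that $\la-w\la$ is in the root lattice. It is the Weyl group of the roots which are integral for $\la$, and the positive ones make it a Coxeter group. Denote its Kazhdan--Lusztig polynomials \cite{KL} by $P_{y,w}$.

\begin{theorem}\label{thm:complex}
Let $G$ be a connected complex reductive group, and let $\pi$ be as in \eqref{eq:cand}. Then
$$
H_D(\pi)=\begin{cases}2^{[l/2]}\,P_{e,w}(1)\;V(2\la-\rho_c)&\text{if }w\in W_\la,\\ 0&\text{otherwise.}\end{cases}
$$
\end{theorem}

\begin{corollary}\label{cor:complex}
Let $\pi$ be as in \eqref{eq:cand}.
\begin{itemize}
\item[(a)] $H_D(\pi)\ne0$ if and only if the highest weight of the lowest $K$-type of $\pi$ is congruent to $2\la$ modulo the root lattice. This always holds if $G$ is adjoint.
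\item[(b)] Equation \eqref{eq:multone} holds if and only if $w\in W_\la$ and the Schubert variety of $w$, for the integral root system, is rationally smooth.
\item[(c)] If $H_D(\pi)\neq0$ and $\pi$ is parabolically induced from an irreducible module with maximal annihilator, then \eqref{eq:multone} holds.
\end{itemize}
\end{corollary}

The unitary modules listed in \cite[Theorem 3.1]{BDW} are induced as in (c). So their multiplicity-one property follows from that list with no knowledge of their $K$-spectra. We do not give a new proof of the list itself. Outside the unitary dual the multiplicity is unbounded, even for Hermitian modules (Example \ref{ex:3412}).

\subsection{Real groups}
Theorem \ref{thm:complex} comes from a formula which holds for every $G$. We extend the $K$-type multiplicities of $\pi$ to a function on $\ft^*$ in the usual way:
$$m_\pi(\zeta)=\sgn(v)\,[\pi:V(\eta)]\qquad\text{if }\zeta+\rho_c=v(\eta+\rho_c)$$
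for some $v\in W_K$ and some $K$-type $V(\eta)$, and $m_\pi(\zeta)=0$ otherwise.

Let $V(\tau)$ be a genuine $\wti K$-type and put $\La=\tau+\rho_c$. List the nonzero weights of $\ft$ in $\fp$ as $\pm\beta_1,\dots,\pm\beta_n,\pm\al_1,\dots,\pm\al_k$, with
$\langle\La,\beta_j\rangle>0$ and $\langle\La,\al_i\rangle=0$.
For $\sig\in\{\pm1\}^k$, set $\rho_\sig=\frac12\sum\sig_i\al_i$ and
\begin{equation}\label{eq:N}
N_{\tau,\sig}(\pi)=\sum_{t\in\{\pm1\}^n}t_1\cdots t_n\;m_\pi\Big(\tau+\rho_\sig+\tfrac12\sum_jt_j\beta_j\Big),\qquad
N_\tau(\pi)=\sum_\sig N_{\tau,\sig}(\pi).
\end{equation}
Finally, let $\fg=\ovl\fn\oplus\fh\oplus\fn$ be any triangular decomposition for which $\La$ is dominant, and let $\rho$ be the half sum of the roots of $\fn$.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible $(\fg,K)$-module with infinitesimal character $\La=\tau+\rho_c$. Then
$$
[H_D(\pi):V(\tau)]\;=\;2^{[a/2]}\,|N_\tau(\pi)|\;=\;2^{[a/2]}\sum_j\dim H_j(\ovl\fn,\pi)_{\La-\rho},
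$$
where the subscript denotes a $\ft$-weight space. The nonzero integers among the $N_{\tau,\sig}(\pi)$ all have the same sign.
\end{theorem}

By Theorems \ref{thm:HP} and \ref{thm:main}, the Dirac cohomology of an irreducible module is determined by its infinitesimal character and finitely many $K$-type multiplicities.

The closest earlier results for nonunitary modules are as follows. When $\fa=0$ and $\La$ is regular, $\pm N_\tau(\pi)$ is a multiplicity in the Dirac index. Huang \cite{H} proved in this situation that the index vanishes only if $H_D(\pi)$ does, and we claim no novelty for this case. For singular $\La$, the index can vanish while $H_D(\pi)$ does not \cite{DDY}. For $\fa\neq0$ the index is always zero, and the twisted index of \cite{BPT} computes only the difference of two summands of $H_D(\pi)$. The comparison with nilpotent homology was proved for simple highest weight modules by Huang and Xiao \cite{HX}, and for certain unitary modules by Huang, Pand\v zi\'c and Renard \cite{HPR}.

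\medskip
Section \ref{sec:prelim} collects facts on cubic Dirac operators and on the Levi subalgebra $\fl$ defined by $\La$. Section \ref{sec:levi} expresses $[H_D(\pi):V(\tau)]$ through a complex of $\fl$-modules. Section \ref{sec:parity} proves a parity result and deduces that this complex splits. The theorems are proved in Section \ref{sec:proof}, where we also determine the even and odd parts of $H_D(\pi)$ in equal rank.

\section{Preliminaries}\label{sec:prelim}
Fix $\pi$, $\tau$, $\La$ and $\fn$ as in Theorem \ref{thm:main}. Unless stated otherwise, all modules are semisimple over $\ft$. For a reductive subalgebra $\fr$, we add a constant to its Casimir element $\Omega_\fr$ so that it acts by $\langle\xi,\xi\rangle$ at infinitesimal character $\xi$. Since $\La$ is dominant,
\begin{equation}\label{eq:norm}
\|\La+\beta\|>\|\La\|\quad\text{for every nonempty sum $\beta$ of positive roots of $\fg$ or of $\frk$.}
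\end{equation}

\subsection{The Levi subalgebra}
Let $H_\La\in\ft$ be dual to $\La$. Decompose $\fg=\ovl\fu\oplus\fl\oplus\fu$ according to the sign of the eigenvalues of $\operatorname{ad}H_\La$. The Weyl group $W_\fl$ of $\fl$ is the stabilizer of $\La$ in $W$. As $\La$ is regular for $\frk$, we have $\fl\cap\frk=\ft$.

Let $E_\al$ be a root vector of $(\fl,\fh)$. There are no real roots, so $E_\al+\theta E_\al\in\ft$ has nonzero $\ft$-weight and must vanish. Thus all roots of $\fl$ are noncompact imaginary, and they are the $\pm\al_i$. No sum of two of them is a root, since such a root would be compact. Therefore
$$
[\fl,\fl]\cong\mathfrak{sl}(2)^k,\qquad \fl=\fl_1\oplus\fa,\qquad \fl_1=\ft+[\fl,\fl],
$$
with $\fa$ central in $\fl$. Choose the signs of the $\al_i$ so that they are roots of $\fn$, and put $\rho_\fl=\frac12\sum\al_i$. The weight
$$\mu=\La+2\rho\in\ft^*$$
is dominant regular, and $\langle\mu,\check\al_i\rangle=2$.

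For a $\fg$-module $M$, define the $\fl$-modules
$$\CH_j(M)=H_j(\ovl\fu,M)\otimes\bC_{\rho(\fu)}.$$
We call $M$ \emph{acyclic} if they vanish for $j>0$. By the Casselman--Osborne theorem, the action of $Z(\fg)$ on $\CH_j(M)$ is given by the inclusion $Z(\fg)=S(\fh)^W\subset S(\fh)^{W_\fl}=Z(\fl)$.

\begin{lemma}\label{l:euler}
$\sum_j(-1)^j\dim\CH_j(\pi)_{\La+\rho_\sig}=(-1)^nN_{\tau,\sig}(\pi)$.
\end{lemma}
\begin{proof}
By Kostant's theorem and admissibility, the $\zeta$-weight space of $H_*(\ovl\fu\cap\frk,\pi)$ is finite-dimensional, with Euler characteristic $m_\pi(\zeta)$. The Hochschild--Serre spectral sequence for $\ovl\fu\cap\frk\subset\ovl\fu$ (see \cite[\S5.2]{V1}) shows that $H_*(\ovl\fu,\pi)$ and $H_*(\ovl\fu\cap\frk,\pi)\otimes\bigwedge^*(\ovl\fu\cap\fp)$ have the same Euler characteristic in each weight. Apply this to the weight $\La+\rho_\sig-\rho(\fu)=\tau+\rho_\sig-\frac12\sum\beta_j$.
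\end{proof}

There are three irreducible weight modules for $\mathfrak{sl}(2)$ with odd weights and the infinitesimal character of $\bC^2$. They are $L_0=\bC^2$ and the modules $L_{\pm1}$ with weights $\pm3,\pm5,\dots$. Put
$$\Xi=\mu+\rho_\fl+\textstyle\sum\bZ\al_i.$$
The irreducible $\fl$-modules with infinitesimal character $\mu$ and weights in $\Xi$ are then
$$L_\sig=L_{\sig_1}\boxtimes\dots\boxtimes L_{\sig_k},\qquad\sig\in\{-1,0,1\}^k,$$
with the center of $\fl$ acting by $\mu$. Let $d(\sig)$ be the number of zero entries of $\sig$.

\begin{lemma}\label{l:sl2}
$\Ext^m_{(\fl_1,\ft)}(L_\sig,L_{\sig'})=0$ unless $m\equiv d(\sig)+d(\sig')\pmod 2$.
\end{lemma}
\begin{proof}
The center of $\fl_1$ lies in $\ft$, so the K\"unneth formula reduces us to $\mathfrak{sl}(2)$. If $M_b$ is the Verma module of lowest weight $b$, then $\Ext^*(M_b,N)$ is the cohomology of the lowering operator $N_b\to N_{b-2}$. Since $L_1=M_3$, the group $\Ext^*(L_1,N)$ lies in degree $0$ for $N=L_1$, lies in degree $1$ for $N=L_0$, and vanishes for $N=L_{-1}$. The case of $L_{-1}$ is symmetric. Likewise $\Ext^*(M_{-1},N)$ lies in degree $0$ for $L_0$, lies in degree $1$ for $L_{-1}$, and vanishes for $L_1$. The sequence $0\to L_1\to M_{-1}\to L_0\to0$ now gives the claim for $L_0$.
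\end{proof}

\subsection{Cubic Dirac operators}
For $\fr=\fg,\frk,\fl$, let $S_\fr$ be a spin module for the orthogonal complement of $\ft$ in $\fr$. We may take
$$
S_\fg=S_\frk\otimes S_G=\big(\textstyle\bigwedge^*\ovl\fu\otimes\bC_{\rho(\fu)}\big)\otimes S_\fl .
$$
The weights of $S_\fl$ are the $\rho_\sig$, $\sig\in\{\pm1\}^k$, each with multiplicity $2^{[a/2]}$. Let $D(\fr,\fr')$ be Kostant's cubic Dirac operator for $\fr'\subset\fr$. It has no cubic term when the pair is symmetric, and $D=D(\fg,\frk)$. We use three facts from \cite{Ko2} and \cite{HPR}; see also \cite[Chapter 9]{HP2}. The subscript $\Delta$ refers to the diagonal action.
\begin{itemize}
\item[(D1)] $D(\fr,\fr')^2=-\Omega_\fr+\Omega_{\fr',\Delta}$.
\item[(D2)] For $\fr=\frk$ or $\fl$, one has $D(\fg,\ft)=D(\fg,\fr)+D_\Delta(\fr,\ft)$, and the two terms anticommute.
\item[(D3)] On $M\otimes\bigwedge^*\ovl\fu$, the operator $D(\fg,\fl)$ is the sum of a nonzero multiple of the $\ovl\fu$-homology differential and an operator of degree $+1$.
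\end{itemize}

\begin{lemma}\label{l:torus}
The operator $D(\fg,\ft)$ has square zero on $(\pi\otimes S_\fg)_\La$. Its cohomology there has dimension $[H_D(\pi):V(\tau)]$.
\end{lemma}
\begin{proof}
The first claim is (D1). Write $\pi\otimes S_G=\bigoplus M_\eta\otimes V(\eta)$. Both terms in (D2), for $\fr=\frk$, preserve $M_\eta\otimes(V(\eta)\otimes S_\frk)_\La$. On this space the anticommutator of $D(\fg,\ft)$ and $D_\Delta(\frk,\ft)$ is $2(\|\La\|^2-\|\eta+\rho_c\|^2)$. So the cohomology vanishes unless $\|\eta+\rho_c\|=\|\La\|$.

If the space is nonzero, then $\eta+\rho_c-\La$ is a sum of positive roots. By \eqref{eq:norm}, only $\eta=\tau$ contributes. In that case $(V(\tau)\otimes S_\frk)_\La$ is a line, on which $D(\frk,\ft)$ is zero. What remains is the cohomology of $D$ on $M_\tau$.
\end{proof}

\subsection{General strategy}
The Dirac index obeys a translation principle \cite{MPV}, but Dirac cohomology is not additive, and that argument does not apply to it. We write $\pi$ as the translate of an irreducible module $Y$ with regular infinitesimal character $\mu$, and translate a resolution of $Y$. On the resolution $D^2$ is zero only up to homotopy. We add the homotopy to the differential, as in the theory of matrix factorizations \cite{E}. Taking $\ovl\fu$-coinvariants leads to a complex of $\fl$-modules with homotopies. A parity argument at $\mu$ then shows that the complex and its homotopies split.

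\section{Reduction to the Levi Subalgebra}\label{sec:levi}
In this section $\fr$ is $\fg$ or $\fl$, and differentials $\partial$ have degree $-1$.

\subsection{Dirac cohomology of complexes}
\begin{definition}
A {\bf $\La$-complex} for $\fr$ is a bounded complex $(P,\partial)$ of $\fr$-modules with an $\fr$-linear map $h$ of degree $+1$ such that
$$h^2=0,\qquad\partial h+h\partial=\Omega_\fr-\|\La\|^2.$$
Morphisms are required to commute with $\partial$ and $h$.
\end{definition}
Let $\delta$ be the operator on $(P\otimes S_\fr)_\La$ which equals $\partial+h+(-1)^jD(\fr,\ft)$ on $P_j\otimes S_\fr$. By (D1), $\delta^2=0$. Put $\bH_\fr(P)=\Ker\delta/\operatorname{Im}\delta$. The module $\pi$ is a $\La$-complex in degree $0$, and Lemma \ref{l:torus} says that
\begin{equation}\label{eq:HH}
[H_D(\pi):V(\tau)]=\dim\bH_\fg(\pi).
\end{equation}
Note that $\bH_\fl(P)$ involves only the weights $\La+\rho_\sig$ of $P$.

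\begin{lemma}\label{l:complexes}
{\rm (a)} A morphism of $\La$-complexes which is a quasi-isomorphism for $\partial$ induces an isomorphism on $\bH_\fr$.

{\rm (b)} If $P$ is a $\La$-complex of acyclic $\fg$-modules, then $\bH_\fg(P)\cong\bH_\fl(\CH_0(P))$.
\end{lemma}
\begin{proof}
Consider spaces with a bounded grading and a differential $\delta=\delta_{-1}+\delta_0+\delta_1$, where $\delta_i$ has degree $i$. We claim that a map of degree zero which commutes with $\delta$, and is a quasi-isomorphism for $\delta_{-1}$, is one for $\delta$. Passing to the cone, it suffices to show that $\delta$ is exact when $\delta_{-1}$ is. If $\delta v=0$, the lowest component of $v$ is killed by $\delta_{-1}$, so it equals $\delta_{-1}v'$ for a homogeneous $v'$. Then $v-\delta v'$ starts in a higher degree. Repeating this proves the claim.

Part (a) follows by using the grading of $P$. In (b), $\CH_0(P)$ is a $\La$-complex because $\Omega_\fg$ acts on it as $\Omega_\fl$. Grade $(P\otimes S_\fg)_\La$ by the degree in $\bigwedge^*\ovl\fu$, and place $(\CH_0(P)\otimes S_\fl)_\La$ in degree $0$. Map the first space to the second by projecting to degree $0$ and dividing by $\ovl\fu P$. By (D2) and (D3), this map commutes with $\delta$, and $\delta_{-1}$ is the $\ovl\fu$-homology differential up to nonzero scalars. Since the $P_j$ are acyclic, the claim applies.
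\end{proof}

\subsection{Translation}
Let $R$ be the completion of $S(\fh)=\bC[\fh^*]$ at $\mu$. As $\mu$ is regular, $R$ is also the completion of $Z(\fg)$ and of $Z(\fl)$ at $\mu$, and it is flat over both. Put $U_R(\fr)=U(\fr)\otimes_{Z(\fr)}R$. For a weight $\eta$, define $c_\eta\in R$ by $c_\eta(\xi)=\langle\xi+\eta,\xi+\eta\rangle$, and let $c=c_{-2\rho}$. Then $c(\mu)=\|\La\|^2$.

If $M$ is a $U_R(\fr)$-module and $E$ is a finite-dimensional semisimple $\fr$-module, then
\begin{equation}\label{eq:kostant}
\prod_{\eta}(\Omega_\fr-c_\eta)=0\quad\text{on }M\otimes E.
\end{equation}
Here $\eta$ runs over the $\fh$-weights of $E$, and $R$ acts through $M$. This identity is due to Kostant \cite{Ko1}. Indeed, the coefficients of the polynomial lie in $Z(\fr)$, so the product is an element of $U(\fr)\otimes\operatorname{End}E$. It is zero because it kills $V\otimes E$ for every finite-dimensional irreducible $V$.

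Let $F$ be the irreducible finite-dimensional $\fg$-module of lowest weight $-2\rho$. Let $F_0,F_1,\dots$ be the eigenspaces of $H_\La$ on $F$, in increasing order of eigenvalue. Then $F_0$ is the irreducible $\fl$-module of lowest weight $-2\rho$. For $U_R(\fg)$-modules and $U_R(\fl)$-modules respectively, define
$$
\psi_\fg M=\Ker(\Omega_\fg-c\mid M\otimes F),\qquad
\psi_\fl M=\Ker(\Omega_\fl-c\mid M\otimes F_0).
$$
By \eqref{eq:norm}, $c_\eta-c$ is a unit of $R$ for each weight $\eta\ne-2\rho$ of $F$. So \eqref{eq:kostant} shows that these kernels are natural direct summands, and that $\Omega_\fr-c$ is invertible on their complements. In particular $\psi_\fg$ and $\psi_\fl$ are exact and $R$-linear.

On modules with infinitesimal character $\mu$, these are the usual translation functors from $\mu$ to $\La$. By the translation principle \cite[Chapter VII]{KnV}, we may fix an irreducible $(\fg,K)$-module $Y$ with infinitesimal character $\mu$ such that
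$$\psi_\fg Y\cong\pi.$$
For $\mathfrak{sl}(2)$, translation to the wall kills $L_0$, and takes $L_{\pm1}$ to the module with weights $\pm1,\pm3,\dots$. Hence, for $\sig\in\{\pm1\}^k$ and $\sig'\in\{-1,0,1\}^k$,
\begin{equation}\label{eq:psiL}
\dim(\psi_\fl L_{\sig'})_{\La+\rho_\sig}=\begin{cases}1&\text{if }\sig'=\sig,\\0&\text{otherwise.}\end{cases}
\end{equation}

Regularity of $\mu$ gives $Z(\fl)\otimes_{Z(\fg)}R\cong\prod_{w\in W_\fl\backslash W}R$. For a $U_R(\fg)$-module $M$ we therefore have $\CH_j(M)=\bigoplus_w\CH^w_j(M)$, where $z\in Z(\fl)$ acts on $\CH_j^w(M)$ as the element $\xi\mapsto z(w\xi)$ of $R$. The summand $\CH^e_j(M)$ is a $U_R(\fl)$-module.

\begin{lemma}\label{l:translate}
If $M$ is an acyclic $U_R(\fg)$-module, then $\psi_\fg M$ is acyclic. There is a natural $\fl$-map $\psi_\fl\CH_0^e(M)\to\CH_0(\psi_\fg M)$, which is bijective on the weight spaces for the weights $\La+\rho_\sig$.
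\end{lemma}
\begin{proof}
As an $(\fl+\ovl\fu)$-module, $M\otimes F$ has a filtration with quotients $M\otimes F_i$, where $\ovl\fu$ acts trivially on $F_i$, and with $M\otimes F_0$ as a submodule. So $M\otimes F$ and its summand $\psi_\fg M$ are acyclic. Moreover $\CH_0(M\otimes F)$ has a filtration with quotients $\CH_0^w(M)\otimes F_i$, and with $\CH_0^e(M)\otimes F_0$ as a submodule. The kernel of $\Omega_\fl-c$ on $\CH_0(M\otimes F)$ is $\CH_0(\psi_\fg M)$. Its kernel on the submodule is $\psi_\fl\CH_0^e(M)$. This defines the map.

It remains to show that $\Omega_\fl-c$ is invertible on every other quotient in which $H_\La$ has the eigenvalue $\|\La\|^2$. On $\CH^w_0(M)$, the element $H_\La$ acts as $\xi\mapsto\langle\La,w\xi\rangle$. Since $R$ is local, its only eigenvalue there is $\langle\La,w\mu\rangle$. Kostant's identity on $\CH_0^w(M)\otimes F_i$ reads $\prod(\Omega_\fl-c_{w^{-1}\eta})=0$, with $\eta$ running over the weights of $F_i$. So $\Omega_\fl-c$ is invertible unless $-2w\rho$ is a weight of $F_i$. In that case $H_\La$ acts by
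$$\langle\La,w\mu-2w\rho\rangle=\langle\La,w\La\rangle.$$
This equals $\|\La\|^2$ only if $w\in W_\fl$, and then $i=0$.
\end{proof}

\subsection{Koszul modules}
Choose a basis $H_1,\dots,H_r$ of $\fh$ whose first $a$ elements span $\fa$. The elements $x_i=H_i-\mu(H_i)$ generate the maximal ideal of $R$. Consider the differential graded algebra
$$
A(\fr)=U_R(\fr)\otimes\textstyle\bigwedge(e_1,\dots,e_r),\qquad\deg e_i=1,\quad\partial e_i=x_i .
$$
A dg $A(\fr)$-module is a complex of $U_R(\fr)$-modules with anticommuting endomorphisms $e_i$ of degree $1$ such that $\partial e_i+e_i\partial=x_i$. We call it a {\bf Koszul module} if it is bounded. Any module with infinitesimal character $\mu$ is a Koszul module, with $e_i=0$. Write $c-\|\La\|^2=\sum f_ix_i$ with $f_i\in R$. If $P$ is a Koszul module, then $\psi_\fr P$ is a $\La$-complex with $h=\sum f_ie_i$.

Every dg module has a semifree resolution built from shifts of the modules $A(\fr)\otimes_{U(\ft)}\bC_\eta$. Also, for any dg module $P$ and integer $N$, the \emph{truncation} $P/(P_{>N}+\partial P_{N+1})$ is a dg module.

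Take such a resolution of $Y$, in degrees $\geq0$. Its terms are direct sums of modules $R\otimes_{Z(\fg)}U(\fg)\otimes_{U(\ft)}\bC_\eta$. These are acyclic by the Poincar\'e--Birkhoff--Witt theorem and flatness of $R$. Truncate at some $N>\dim\fu$. The new top term $M$ is acyclic too, since $\CH_j(M)=\CH_{j+N}(Y)=0$ for $j>0$. We obtain a Koszul module $P$ with acyclic terms and a quasi-isomorphism $P\to Y$.

Let $\sC$ be the direct summand of $\CH_0^e(P)$ with weights in $\Xi$. It is a Koszul module for $\fl$, and $H_j(\sC)$ is the part of $\CH_j^e(Y)$ with weights in $\Xi$.

\begin{proposition}\label{p:reduce}
{\rm (a)} $[H_D(\pi):V(\tau)]=\dim\bH_\fl(\psi_\fl\sC)$.

{\rm (b)} $\CH_j(\pi)_{\La+\rho_\sig}\cong(\psi_\fl H_j(\sC))_{\La+\rho_\sig}$ for $\sig\in\{\pm1\}^k$.

{\rm (c)} $H_*(\ovl\fn,\pi)_{\La-\rho}$ is the $(\La-\rho_\fl)$-weight space of the $(\ovl\fn\cap\fl)$-hyperhomology of $\psi_\fl\sC$.
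\end{proposition}
\begin{proof}
The map $\psi_\fg P\to\pi$ is a quasi-isomorphism of $\La$-complexes, and $\psi_\fg P$ has acyclic terms. Hence $\CH_0(\psi_\fg P)$ computes $\CH_*(\pi)$, and its $(\ovl\fn\cap\fl)$-hyperhomology is $H_*(\ovl\fn,\pi)\otimes\bC_{\rho(\fu)}$. By \eqref{eq:HH} and Lemma \ref{l:complexes}, we also have $[H_D(\pi):V(\tau)]=\dim\bH_\fl(\CH_0(\psi_\fg P))$.

The three quantities in the statement involve only the weights $\La+\rho_\sig$ of $\CH_0(\psi_\fg P)$. In $\CH_0^e(P)\otimes F_0$, these weights occur only in $\sC\otimes F_0$. By Lemma \ref{l:translate}, we may replace $\CH_0(\psi_\fg P)$ by $\psi_\fl\sC$.
\end{proof}

\section{A Parity Result}\label{sec:parity}
We now show that $\sC$ is isomorphic to its homology. The input is parity vanishing for intersection cohomology. For linear groups and integral infinitesimal character this is a theorem of Lusztig and Vogan \cite{LV,V2}; see also \cite{MS}. We need it along closed orbits only, but for covering groups and nonintegral twists, so we include a proof. It follows the induction in \cite{LV}, and the use of intertwining functors in \cite{HMSW}.

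\subsection{Stalks along closed orbits}\label{sec:stalks}
The center of $\fg$ acts on $Y$ by scalars, so in Sections \ref{sec:stalks} and \ref{sec:uhom} we may assume that $\fg$ is semisimple. Let $\CB$ be its flag variety. Let $\mathbf K$ be the complexification of a finite connected cover of $K$, chosen so that it maps to the simply connected group of $\fg$.

For a rational weight $\xi$, let $\sD_\xi$ be the $\mathbf K$-equivariant constructible derived category of $\xi$-twisted sheaves on $\CB$. These are sheaves on the base affine space, with prescribed monodromy of finite order along the fibers. The simple perverse objects are the $\IC(Q,\gamma)$, where $Q$ is an orbit and $\gamma$ is an irreducible equivariant twisted local system on $Q$. Each $\gamma$ has finite monodromy, so the theory of weights and the decomposition theorem \cite{BBD} apply.

For $w\in W$, let $I_w=\mathrm{pr}_{1!}\mathrm{pr}_2^*:\sD_\xi\to\sD_{w\xi}$ be the intertwining functor defined by the pairs in relative position $w$. Thus
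$$(I_w\CF)_x=R\Gamma_c(\CB_w(x),\CF),$$
where $\CB_w(x)$ is the Bruhat cell of $w$ with respect to $x$. For a set $\Sigma$ of simple reflections, let $p_\Sigma$ be the projection to the partial flag variety of type $\Sigma$. The following facts are standard \cite{BB2}, \cite[\S3]{LY}. In them $s$ is a simple reflection.
\begin{itemize}
\item[(I1)] $I_vI_w\cong I_{vw}$ if the lengths add.
\item[(I2)] If $s$ is integral for $\xi$, the twist descends along $p_s$. With $\Theta_s=p_s^*p_{s*}$, there is an exact triangle $I_s\CF\to\Theta_s\CF\to\CF$, and $I_s\Theta_s\cong\Theta_s[-2]$.
\item[(I3)] If $s$ is not integral, then $I_s\cong\mathrm{pr}_{1*}\mathrm{pr}_2^*$ and $I_sI_s\cong[-2]$. The equivalence $I_s[1]$ preserves simple perverse sheaves.
\end{itemize}
The functor $I_s$ commutes with restriction to a locally closed union of fibers of $p_s$, and with extension by zero from it. By (I2) and (I3), it also commutes with $*$-extension.

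A fiber of $p_s$ which meets an orbit $Q$ meets it in a finite set, in the whole fiber, or in the complement of one or two points. In the last case $s$ is a \emph{descent} of $Q$. Two points are missing exactly when the simple root is real. If all descents of $Q$ are real and $\Sigma$ is the set of them, then $p_\Sigma(Q)$ consists of $\theta$-stable parabolic subalgebras. So it is closed, and $\ovl Q=p_\Sigma^{-1}p_\Sigma(Q)$. See \cite{V2,HMSW}.

Call $\CF$ \emph{even} if $(I_w\CF)_x$ has no cohomology in odd degrees, for all $w\in W$ and all $\theta$-stable $x\in\CB$. Say that $\CF$ \emph{has a parity} if $\CF$ or $\CF[1]$ is even.

\begin{proposition}\label{p:stalks}
Every simple perverse sheaf $\CM=\IC(Q,\gamma)$ in $\sD_\xi$ has a parity.
\end{proposition}
\begin{proof}
We use induction on $\dim Q$, for all $\xi$ at once.

\smallskip
\emph{Step 1: Operations which preserve evenness.} Direct summands of even objects are even. If $s$ is not integral, then $I_wI_s$ is $I_{ws}$ or $I_{ws}[-2]$, so $\CF$ is even if and only if $I_s\CF$ is. If $s$ is integral and $\CF$ is even, then $\Theta_s\CF$ is even. Indeed, for $ws>w$ there is a triangle $I_{ws}\CF\to I_w\Theta_s\CF\to I_w\CF$, and $I_{ws}\Theta_s\CF\cong I_w\Theta_s\CF[-2]$.

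\smallskip
\emph{Step 2: Descents.} Let $s$ be a descent of $Q$, and let $\ell\cong\mathbb P^1$ be a fiber of $p_s$ which meets $Q$. The set $p_s^{-1}p_s(Q)$ is open in $\ovl Q$ and is a homogeneous bundle with fiber $\ell$. So, up to shift, $\CM|_\ell$ is a sum of intermediate extensions of rank one twisted local systems on $\ell\cap Q$. They are all conjugate under the stabilizer of $\ell$. Call $s$ \emph{cuspidal} for $\CM$ if $s$ is real and these local systems have nontrivial monodromy at both missing points.

Suppose that $s$ is not cuspidal. Then each summand is a local system on the complement of a single point $z\in\ell$. Its monodromy at $z$ is trivial if and only if $s$ is integral.

If $s$ is integral, it follows that $\CM=p_s^*\mathcal N[1]$ with $\mathcal N$ simple. Take an orbit $Q'\neq Q$ in $p_s^{-1}p_s(Q)$. It has dimension $\dim Q-1$, and it is a finite cover of $p_s(Q)$. Let $\gamma'$ be an irreducible summand of the pullback to $Q'$ of the local system of $\mathcal N$. By the decomposition theorem, $\mathcal N$ is a summand of $p_{s*}\IC(Q',\gamma')$. Hence $\CM$ is a summand of $\Theta_s\IC(Q',\gamma')[1]$.

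If $s$ is not integral, each summand of $\CM|_\ell$ is the image under $I_s$ of a skyscraper. By (I3), $(I_s\CM)|_\ell$ has finite support. So the simple object $I_s\CM[1]$ is supported in $\ovl Q\setminus Q$.

In both cases $\CM$ has a parity, by Step 1 and induction.

\smallskip
\emph{Step 3: The remaining objects are extensions by zero.} We may now assume that every descent of $Q$ is real. Let $\Sigma$ be the set of descents. Consider all simple objects obtained from $\CM$ by a sequence of functors $I_s[1]$, where at each stage $s\in\Sigma$ is not integral for the current twist. They are supported in $\ovl Q$, and if one of them has a parity, so does $\CM$. By induction and Step 2, we may assume that they all have support $\ovl Q$, and that every $s\in\Sigma$ is cuspidal for all of them. Let $\Gamma$ be the set of their local systems, and let $j:Q\to\CB$ be the inclusion.

For $\gamma_1\in\Gamma$ and $s\in\Sigma$, there is $\gamma_2\in\Gamma$ such that
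\begin{equation}\label{eq:stable}
I_s\,j_!\gamma_1\cong j_!\gamma_2[-1],\qquad I_s\,j_*\gamma_1\cong j_*\gamma_2[-1].
\end{equation}
It suffices to check this over $p_s^{-1}p_s(Q)$. There the $!$-extension, the $*$-extension and the intermediate extension agree, by cuspidality. If $s$ is not integral, \eqref{eq:stable} then holds by the definition of $\Gamma$. If $s$ is integral, $\Theta_s$ kills this extension, because a nontrivial rank one local system on $\bC^\times$ has no cohomology. So (I2) gives \eqref{eq:stable} with $\gamma_2=\gamma_1$.

We claim that $j_*\gamma_1=j_!\gamma_1$ for all $\gamma_1\in\Gamma$. If not, choose $\gamma_1$ and an orbit $Q'\subset\ovl Q\setminus Q$ with $(j_*\gamma_1)|_{Q'}\ne0$ and $\dim Q'$ as large as possible. Since $\ovl{Q'}\neq\ovl Q$, the set $\ovl{Q'}$ is not a union of fibers of $p_\Sigma$. So for some $s\in\Sigma$, a fiber $\ell$ of $p_s$ meets $Q'$ in a nonempty finite set. The generic points of $\ell$ lie in an orbit $Q''\subset\ovl Q$ of larger dimension, and $Q''\neq Q$ by cuspidality. By maximality, $(j_*\gamma_1)|_\ell$ has finite nonempty support. Then $I_sj_*\gamma_1\cong j_*\gamma_2[-1]$ is nonzero on $Q''$, which contradicts maximality. This proves the claim, and in particular $\CM=j_!\gamma[\dim Q]$.

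\smallskip
\emph{Step 4: Their stalks.} Let $x$ be $\theta$-stable. Write $w=w'w''$, with $w''\in W_\Sigma$ and $w'$ shortest in $wW_\Sigma$. By \eqref{eq:stable}, $(I_w\CM)_x$ is a shift of $R\Gamma_c(\CB_{w'}(x)\cap Q,\gamma_1)$ for some $\gamma_1\in\Gamma$.

The stabilizer $\mathbf B$ of $x$ in $\mathbf K$ is a Borel subgroup. A maximal torus of $\mathbf B$ has a unique fixed point $y$ in $\CB_{w'}(x)$, and the Borel subalgebra $y$ contains a fundamental Cartan subalgebra. Every $\mathbf B$-orbit in the complete homogeneous space $p_\Sigma(Q)$ contains a fixed point of this torus. As $p_\Sigma$ is injective on $\CB_{w'}(x)$, it follows that $\CB_{w'}(x)\cap Q$ is either empty or the affine space $\mathbf By$.

If $\Sigma\neq\emptyset$, then $y\notin Q$, because a fundamental Cartan subalgebra has no real roots. All the stalks then vanish. If $\Sigma=\emptyset$, then $(I_wj_!\gamma)_x$ is zero or a sum of copies of the compactly supported cohomology of an affine space. So $j_!\gamma$ is even.
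\end{proof}

\subsection{The $\ovl\fu$-homology of $Y$}\label{sec:uhom}
\begin{proposition}\label{p:parity}
There is $\varepsilon\in\bZ/2\bZ$ such that each $H_j(\sC)$ is a finite direct sum of modules $L_\sig$ with $j+d(\sig)\equiv\varepsilon$.
\end{proposition}
\begin{proof}
Let $\mathcal Y$ be the localization of $Y$ at the dominant regular parameter $\mu$ \cite{BB1}. It is a simple regular holonomic twisted $\mathcal D$-module. The twist is rational, since $2\mu$ is a character of $T$. Let $i:\CB_\fl\to\CB$ be the inclusion of the variety $\CB_\fl\cong(\mathbb P^1)^k$ of Borel subalgebras contained in $\fl+\ovl\fu$. It has the open neighborhood $\exp(\fu)\CB_\fl\cong\fu\times\CB_\fl$. We use the standard formula (compare \cite{Ch})
\begin{equation}\label{eq:fiber}
\CH^e_j(Y)\cong\Gamma(\CB_\fl,L_ji^*\mathcal Y)\otimes\bC_{\rho(\fu)}.
\end{equation}
To see it, first replace $Y$ by the central quotient $U(\fg)_\mu$; neither side needs $\ft$-semisimplicity. Both sides then vanish for $j>0$, and for $j=0$ the natural map identifies both with $U(\fl)_\mu\otimes U(\fu)$. The general case follows from a free resolution, since localization and $\Gamma(\CB_\fl,\cdot)$ are exact.

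Let $\CM$ be the simple perverse sheaf of solutions of $\mathcal Y$. Then $Li^*\mathcal Y$ corresponds to $i^*\CM$, up to a shift. A one-parameter subgroup of $\mathbf K$ which centralizes $\fl$ contracts $\fu\times\CB_\fl$ to $\CB_\fl$. Hence $i^*\CM\cong p_*\CM$, where $p:\fu\times\CB_\fl\to\CB_\fl$ is the projection (see \cite{Br}). Since $i^*$ does not raise weights and $p_*$ does not lower them, $i^*\CM$ is pure. It is therefore a finite direct sum of shifted simple perverse sheaves. By \eqref{eq:fiber}, each $\CH^e_j(Y)$ is semisimple of finite length, and $Li^*\mathcal Y$ is the direct sum of their localizations, placed in homological degree $j$.

Suppose that $L_\sig$ occurs in $\CH_j^e(Y)$. Its localization is the outer product of $d(\sig)$ line bundles and $k-d(\sig)$ delta modules at $T$-fixed points. At a $T$-fixed point $x$ of its support, its derived fiber is nonzero in degree $k-d(\sig)$. So the derived fiber of $\mathcal Y$ at $x$ is nonzero in degree $j+k-d(\sig)$. This fiber is dual to $\CM_x$, up to a shift independent of $x$, and $x$ is $\theta$-stable. Now apply Proposition \ref{p:stalks} with $w=e$.
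\end{proof}

\subsection{Splitting the complex}
The next argument is the one used for parity sheaves in \cite{JMW}. We apply it to Koszul modules, so that it also removes the homotopies.

\begin{proposition}\label{p:split}
There are quasi-isomorphisms of Koszul modules
$$\sC\longleftarrow\sC'\longrightarrow\bigoplus_jH_j(\sC)[j],$$
where $\partial$ and all the $e_i$ are zero on the right.
\end{proposition}
\begin{proof}
For $a\le b\le r$, let $A_b=U_R(\fl)\otimes\bigwedge(e_1,\dots,e_b)$. Write $\Ext_b$ for extensions in the derived category of $\ft$-semisimple dg $A_b$-modules. Let $L=L_\sig$ and $L'=L_{\sig'}$. We claim that
\begin{equation}\label{eq:ext}
\Ext_b^m(L,L')=0\quad\text{unless}\quad m\equiv d(\sig)+d(\sig')\pmod2.
\end{equation}
The algebra $U_R(\fl)=U(\fl_1)\otimes_{Z(\fl_1)}R$ is flat over $U(\fl_1)$. Also
$$A_a\otimes_{U(\fl_1)}L=L\otimes\bC[[x_1,\dots,x_a]]\otimes\textstyle\bigwedge(e_1,\dots,e_a)$$
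is a Koszul resolution of $L$. By adjunction, $\Ext_a^m(L,L')=\Ext^m_{(\fl_1,\ft)}(L,L')$. So the case $b=a$ is Lemma \ref{l:sl2}. For $b>a$, the exact sequence $0\to L[1]\to A_b\otimes_{A_{b-1}}L\to L\to0$ gives exact sequences
$$\Ext_b^{m-2}(L,L')\longrightarrow\Ext_b^m(L,L')\longrightarrow\Ext^m_{b-1}(L,L').$$
Extensions of negative degree vanish, so \eqref{eq:ext} follows by induction on $b$ and $m$.

Write $H_j=H_j(\sC)$. Let $\sC_{\ge j}$ be the dg submodule formed by the cycles of degree $j$ and all terms of higher degree. We show by downward induction that $\sC_{\geq j}\cong\bigoplus_{i\ge j}H_i[i]$ in the derived category of $A_r=A(\fl)$. The connecting map of the triangle $\sC_{\geq j+1}\to\sC_{\ge j}\to H_j[j]$ lies in
$$\bigoplus_{i>j}\Ext_r^{i-j+1}(H_j,H_i).$$
This group is zero by Proposition \ref{p:parity} and \eqref{eq:ext}. So the triangle splits.

Thus a semifree resolution of $\sC$ maps quasi-isomorphically to $\bigoplus H_j[j]$. Both maps factor through its truncation in a sufficiently high degree, which we take as $\sC'$.
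\end{proof}

\section{Proof of Theorems \ref{thm:complex} and \ref{thm:main}}\label{sec:proof}
\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{p:split}, exactness of $\psi_\fl$ and Lemma \ref{l:complexes}(a), we may replace $\sC$ in Proposition \ref{p:reduce} by $\bigoplus H_j(\sC)[j]$. This is a finite direct sum of shifts of modules $L_\sig$, with $h=0$. By \eqref{eq:psiL}, only the $\sig\in\{\pm1\}^k$ contribute. For these, put
$$n_\sig=\sum_j[H_j(\sC):L_\sig].$$

Again by \eqref{eq:psiL}, the space
$$(\psi_\fl L_\sig\otimes S_\fl)_\La=(\psi_\fl L_\sig)_{\La+\rho_\sig}\otimes(S_\fl)_{-\rho_\sig}$$
has dimension $2^{[a/2]}$. The operator $D(\fl,\ft)$ is zero on it. Indeed, there is no cubic term since $(\fl,\ft)$ is symmetric, $\fa$ acts by zero, and the terms with root vectors change the weight of the first factor. Similarly, the $(\La-\rho_\fl)$-weight space of $\psi_\fl L_\sig\otimes\bigwedge^*(\ovl\fn\cap\fl)$ is a line. Parts (a) and (c) of Proposition \ref{p:reduce} now give
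$$
[H_D(\pi):V(\tau)]=2^{[a/2]}\sum_\sig n_\sig,\qquad
\sum_j\dim H_j(\ovl\fn,\pi)_{\La-\rho}=\sum_\sig n_\sig.
$$

By part (b) and \eqref{eq:psiL}, $\dim\CH_j(\pi)_{\La+\rho_\sig}=[H_j(\sC):L_\sig]$. Since $d(\sig)=0$, Proposition \ref{p:parity} shows that this vanishes unless $j\equiv\varepsilon$. Lemma \ref{l:euler} then yields
$$N_{\tau,\sig}(\pi)=(-1)^{n+\varepsilon}\,n_\sig.$$
The sign does not depend on $\sig$, so $\sum n_\sig=|N_\tau(\pi)|$. \qed

\medskip
When $\fa=0$, the decomposition $S_G=S_G^+\oplus S_G^-$ splits $H_D(\pi)$ into two parts $H_D^\pm(\pi)$. We can now say exactly how much cancels in the Dirac index.

\begin{corollary}
In the setting of Theorem \ref{thm:main}, suppose that $\fa=0$. The multiplicities of $V(\tau)$ in $H_D^+(\pi)$ and $H_D^-(\pi)$ are, in some order,
$$\sum_{\sig_1\cdots\sig_k=1}|N_{\tau,\sig}(\pi)|\qquad\text{and}\qquad\sum_{\sig_1\cdots\sig_k=-1}|N_{\tau,\sig}(\pi)|.$$
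\end{corollary}
\begin{proof}
Their sum is $\sum|N_{\tau,\sig}(\pi)|$. Their difference is the multiplicity of $V(\tau)$ in $\pi\otimes(S_G^+-S_G^-)$. By the Brauer--Klimyk formula, this is $\pm\sum\sig_1\cdots\sig_k\,N_{\tau,\sig}(\pi)$. The claim follows because the $N_{\tau,\sig}(\pi)$ have a common sign.
\end{proof}

\subsection{Proof of Theorem \ref{thm:complex}}
Let $G$ be complex and $\tau=2\la-\rho_c$. Then $k=0$, and the $\beta_j$ are the positive roots of $\frk$. By the Weyl denominator formula, \eqref{eq:N} becomes
\begin{equation}\label{eq:Ncomplex}
N_\tau(\pi)=\sum_{v\in W_K}\sgn(v)\,m_\pi(2\la-\rho_c+v\rho_c).
\end{equation}
Modulo the root lattice, the arguments of $m_\pi$ here are congruent to $2\la$, while the weights of $\pi$ are congruent to $\la+w\la$. So $N_\tau(\pi)=0$ if $w\notin W_\la$.

Let $w\in W_\la$. The Kazhdan--Lusztig character formula holds by \cite{BB1,BK}, and by \cite{So} for nonintegral $\la$. Through the equivalence of \cite{BG}, it reads
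\begin{equation}\label{eq:KL}
J(\la,-w\la)=\sum_{y\in W_\la}\sgn(yw)\,P_{y,w}(1)\,X(\la,-y\la)
\end{equation}
in the Grothendieck group. Since $N_\tau$ is additive, it remains to evaluate it on $X=X(\la,-y\la)$.

Put $\mathcal A(\zeta)=\sum_{u\in W_K}\sgn(u)e^{u\zeta}$. By Frobenius reciprocity, $m_X(\zeta)$ is the coefficient of $e^{\la+y\la}$ in $\mathcal A(\zeta+\rho_c)/\mathcal A(\rho_c)$. By \eqref{eq:Ncomplex}, $N_\tau(X)$ is its coefficient in
$$
\frac1{\mathcal A(\rho_c)}\sum_{u,v\in W_K}\sgn(uv)\,e^{2u\la+uv\rho_c}=\sum_{u\in W_K}e^{2u\la}.
$$
For $y\ne e$ we have $\|\la+y\la\|<\|2\la\|$, so the coefficient is $0$. For $y=e$ it is $1$. Hence $N_\tau(\pi)=\sgn(w)P_{e,w}(1)$. The polynomial $P_{e,w}$ has nonnegative coefficients, so Theorem \ref{thm:main} completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:complex}]
The constant term of $P_{e,w}$ is $1$. So $H_D(\pi)\ne0$ if and only if $w\in W_\la$, which is (a). Moreover $P_{e,w}(1)=1$ if and only if $P_{e,w}=1$. This is equivalent to rational smoothness \cite{KL,Ca}, which gives (b).

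In (c), the inducing module has regular infinitesimal character and maximal annihilator. It therefore corresponds to the longest element of its integral Weyl group, and its character is a sum of principal series with coefficients $\pm1$. These have parameters $(\la_L,y\la_R)$ with $\la_L$ fixed. As $\la_L$ and $\la_R$ are regular for $G$, the principal series remain distinct after induction. So the nonzero coefficients in \eqref{eq:KL} are $\pm1$, and $P_{e,w}(1)=1$.
\end{proof}

\begin{example}\label{ex:3412}
Let $G=GL(4m,\bC)$ and $\la=\rho_c$. Let $w$ act as the permutation $3412$ on each of $m$ consecutive blocks of four coordinates. Then $\pi=J(\la,-w\la)$ is Hermitian, because $w$ is an involution. Since $P_{e,w}(q)=(1+q)^m$,
$$H_D(\pi)=2^m\cdot2^{[l/2]}\,V(\rho_c).$$
\end{example}

\end{document}
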